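\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Bp}{\mathcal{B}_p}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Riesz Bases without Gap Conditions]{Riesz Bases without Gap Conditions: Typical Perturbations of a Normal Operator with Discrete Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study perturbations $T+B$ of an arbitrary selfadjoint or normal operator $T$ with discrete spectrum, where $B(1+|T|)^{-p}$ is bounded for some $p<1$. Nothing is assumed about the gaps, growth, multiplicities or location of the eigenvalues of $T$. We prove that for an open dense set of such $B$ the root vectors of $T+B$ form a Riesz basis with parentheses. Every $T+B$ becomes similar to a normal operator after an arbitrarily small change of $B$, with a similarity constant independent of $T$. A gap condition is needed exactly for removing the parentheses. If it holds, they can be removed for an open dense set of $B$. If it fails, a basis of root vectors exists only for a meagre set of $B$.
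\end{abstract}

\maketitle

\section{Statement of main results}

Throughout, $T$ is a normal operator with discrete spectrum in a complex Hilbert space $H$. Thus $H$ has an orthonormal basis $\{\phi_k\}$, finite or countable, with
\[
T\phi_k=t_k\phi_k,
\]
and each bounded subset of $\C$ contains $t_k$ for only finitely many $k$. Fix $p\in(-\infty,1)$ and put
\[
\rho(z)=(1+|z|)^p .
\]
Let $\Bp$ be the Banach space of operators
\[
B=B_0\,\rho(T),\quad B_0\ \text{bounded},\qquad \|B\|_p=\|B_0\| .
\]
For $p=0$ these are all bounded operators. Each $B\in\Bp$ is $T$-compact. Hence $L=T+B$ is closed on $\dom T$, and $z-L$ is a Fredholm operator of index zero for every $z$. We write $R(z)=(z-L)^{-1}$ for $z\notin\Sp L$.

We divide the plane into squares whose size is comparable to $\rho$. Let $|z|_\infty=\max(|\Re z|,|\Im z|)$ and
\[
\mathcal A_\nu=\{z:\ 2^\nu\le |z|_\infty\le 2^{\nu+1}\},\qquad r_\nu=2^{\lfloor p\nu\rfloor},\qquad \nu=0,1,\dots
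\]
Given $D\in\{1,2,4,\dots\}$, let $\nu(D)\ge0$ be the least integer such that
\begin{equation}\label{nuD}
Dr_\nu\le 2^{\nu-1}\quad\forall\,\nu\ge\nu(D).
\end{equation}
Set $\Pi_0=\{z: |z|_\infty\le2^{\nu(D)}\}$. Cut each $\mathcal A_\nu$ with $\nu\ge\nu(D)$ into dyadic squares of side $Dr_\nu$, and enumerate all these squares as $\Pi_1,\Pi_2,\dots$. Denote the center of $\Pi_j$ by $z_j$ and its side by $\ell_j$, and put
\[
\Gamma_D=\bigcup_{j\ge0}\partial\Pi_j .
\]
We call $L$ \emph{$(D,\sigma)$-separated} if
\begin{equation}\label{sep}
z\notin\Sp L\quad\text{and}\quad \|\rho(T)R(z)\|\le\sigma
\end{equation}
for all $z\in\Gamma_D$.

\begin{proposition}\label{P1}
For all $b,\delta>0$ there are $D$ and $\sigma$, depending only on $p,b,\delta$, with the following property. If $\|B\|_p\le b$, then $T+B+E$ is $(D,\sigma)$-separated for some $E\in\Bp$ with $\|E\|_p\le\delta$.
\end{proposition}

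A separated operator has compact resolvent, so we can form the finite rank projections
\[
P_j=\frac1{2\pi i}\int_{\partial\Pi_j}R(z)\,dz,\qquad H_j=P_jH,\qquad j\ge0 .
\]

\begin{proposition}\label{P2}
Suppose $\|B\|_p\le b$ and $L=T+B$ is $(D,\sigma)$-separated. Then, with $C$ depending only on $p,b,D,\sigma$,
\begin{align}
\label{riesz}
C^{-1}\|f\|^2\le\sum_j\|P_jf\|^2&\le C\|f\|^2 &&\forall f\in H,\\
\label{weighted}
\sum_j\ell_j^2\|P_jf\|^2&\le C\|\rho(T)f\|^2 &&\forall f\in\dom\rho(T).
\end{align}
\end{proposition}

By (\ref{riesz}), $\{P_j\}$ is a Riesz system of projections: it is similar to a complete system of orthogonal projections. In other words, the root vectors of $L$ form a Riesz basis with parentheses.

\begin{theorem}\label{T1}
For every $T$ and every $p<1$ there is an open dense set $\mathcal O\subset\Bp$ such that, for $B\in\mathcal O$, the spectrum of $T+B$ is discrete and its root vectors form a Riesz basis with parentheses. The parentheses group the eigenvalues lying in the same square $\Pi_j$, for some $D$ depending on $B$.
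\end{theorem}

The known theorems of this kind treat every $B$ in a given class, and they require the spectrum of $T$ to be sparse or to have wide gaps. The theorem of Markus and Matsaev \cite[Thm.~6.12]{markus} assumes that the $t_k$ lie on finitely many rays and that
\begin{equation}\label{MM}
\liminf_{r\to\infty}r^{p-1}\,\#\{k:|t_k|\le r\}<\infty .
\end{equation}
See \cite{shk16,wyss,motsh} for its extensions. The theorems on local subordination, due to Adduci and Mityagin \cite{am1,am2}, Shkalikov \cite{shk10}, and Mityagin and Siegl \cite{ms19,ms26}, compare $\|B\phi_k\|$ or $|\langle B\phi_k,\phi_n\rangle|$ with the gaps. In Theorem \ref{T1} the eigenvalues may grow arbitrarily slowly and may be spread over the whole plane. In this generality an individual $T+B$ need not even have discrete spectrum (see Section \ref{appl}).

A further small correction removes both the parentheses and the associated vectors.

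\begin{theorem}\label{T2}
For all $p<1$ and $b,\delta>0$ there is a number $\kappa=\kappa(p,b,\delta)$ with the following property. For every $T$ and every $B$ with $\|B\|_p\le b$ there are $E\in\Bp$ and a bounded invertible operator $V$ with
\[
\|E\|_p\le\delta,\qquad \|V\|\,\|V^{-1}\|\le\kappa,
\]
such that $V^{-1}(T+B+E)V$ is a normal operator with discrete spectrum. In particular, $T+B+E$ has a Riesz basis of eigenvectors.
\end{theorem}

The closest earlier work concerns matrices. Davies \cite{davies} asked how well a matrix can be diagonalized after a small perturbation. For $n\times n$ contractions, Banks, Kulkarni, Mukherjee and Srivastava \cite{bkms} obtained $\kappa\le4n^{3/2}(1+1/\delta)$; see \cite{colbrook} for a deterministic regularization. They also record the question of Davidson, Herrero and Salinas \cite{dhs} whether $n$ can be eliminated. That is the case $T=0$ of Theorem \ref{T2}, and we prove it along the way as Lemma \ref{Lmat}. It cannot simply be applied to truncations of $T+B$, because their norms are unbounded.

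We now consider the gap condition
\begin{equation}\label{gap}
\sup_{z\in\C}\ \#\{k:\ |t_k-z|\le\rho(z)\}<\infty .
\end{equation}
If $t_k\uparrow\infty$ and $p=0$, it says that $t_{k+q}-t_k>d$ for some $q$, some $d>0$ and all $k$. This is condition (1.1) of \cite{am2}. If $t_k=k^\alpha$, then (\ref{gap}) says that $p\le1-1/\alpha$.

\begin{proposition}\label{P3}
Suppose $L=T+B$ is $(D,\sigma)$-separated. Then $\sup_j\dim H_j<\infty$ if and only if (\ref{gap}) holds.
\end{proposition}

\begin{theorem}\label{T3}
Let $p<1$.
\begin{enumerate}
\item If (\ref{gap}) holds, then for all $B$ in an open dense subset of $\Bp$ the eigenvalues of $T+B$ are algebraically simple and the normalized eigenvectors form a Riesz basis.
\item If (\ref{gap}) fails, then for all $B$ in a dense $G_\delta$ subset of $\Bp$ no sequence of root vectors of $T+B$ is a Schauder basis of $H$.
\end{enumerate}
\end{theorem}

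For $t_k=k^\alpha$, $\alpha>1/2$, Adduci and Mityagin \cite{am1,am2} obtain a Riesz basis when $\|B\phi_k\|=o(k^{\alpha-1})$. They show by an example that $o$ cannot be replaced by $O$. Their example belongs to $\Bp$ with $p=1-1/\alpha$. By Theorem \ref{T3}, such examples are nowhere dense at this exponent and typical at every larger $p<1$. By Theorem \ref{T1}, parentheses typically restore the basis property at every exponent.

The gaps in Proposition \ref{P1} come from an extremal problem: we maximize the sum of the distances from the eigenvalues to a line, minus a multiple of the squared Hilbert--Schmidt norm of the correction. Auxiliary perturbations that open gaps appear in the artificial lacuna method of Markus and Matsaev (see \cite{markus,shk16}). There they are at least as large as $B$ and are removed afterwards, whereas ours are arbitrarily small compared with $B$. The idea of keeping the resolvent of a slightly perturbed matrix bounded on a grid is the pseudospectral shattering of \cite{bgks}, where the perturbation is random and the bounds depend on the dimension.

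\section{Technical preliminaries}

The letters $C,c$ denote positive constants which may change from line to line. Inner products are linear in the first argument, and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{Lrho}
There are $\theta\in[0,1)$ and $C$, depending only on $p$, such that for all $t,z\in\C$
\begin{equation}\label{temp}
C^{-1}(1+d)^{-C}\le\frac{\rho(t)}{\rho(z)}\le C(1+d)^{\theta},\qquad d=\frac{|t-z|}{\rho(z)} .
\end{equation}
\end{lemma}

\begin{proof}
If $p\ge0$, then $(1+|t|)/(1+|z|)\le1+d$, and the upper bound holds with $\theta=p$. Let $p<0$. If $1+|t|\ge(1+|z|)/2$, the ratio is at most $2^{|p|}$. Otherwise $2d\ge(1+|z|)^{1+|p|}$, and the ratio is at most $(1+|z|)^{|p|}\le(2d)^\theta$ with $\theta=|p|/(1+|p|)$.

For the lower bound suppose $x=\rho(z)/\rho(t)\ge1$. The upper bound with $t$ and $z$ interchanged gives $x\le C(1+dx)^\theta\le C(1+d)^\theta x^\theta$. Now solve for $x$.
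\end{proof}

In the rest of this section all spaces have finite dimension, and all unspecified constants are absolute. The next lemma says that an operator which almost commutes with a normal operator almost attains its norm on a spectrally localized vector. It is a form of operator norm localization (cf.\ \cite{ctwy}).

\begin{lemma}\label{Lloc}
Suppose $N$ is normal, $W\ne0$, $\beta>0$ and $\|NW-WN\|\le\beta\|W\|$. Then there are $w_0\in\C$ and a unit vector $x$ with
\[
\|Wx\|\ge\|W\|/3,\qquad \|(N-w_0)x\|\le6\beta .
\]
\end{lemma}

\begin{proof}
Normalize $\|W\|=1$ and choose $y$ with $\|y\|=\|Wy\|=1$. For $\xi\in\C$ the operator $U_\xi=\exp(\bar\xi N-\xi N^*)$ is unitary, and $\Phi(\xi)=U_\xi^{-1}WU_\xi$ satisfies $\|\partial\Phi/\partial\bar\xi\|\le\beta$. By the Cauchy--Pompeiu formula, the mean of $\Phi$ over $|\xi|=r$ differs from $W=\Phi(0)$ by at most $2r\beta$. Let $\xi$ be a rotation invariant complex Gaussian variable with $\mathbb E|\xi|^2=s^2$, where $s=1/(4\beta)$. Then
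\[
\mathbb E\|WU_\xi y\|\ge1-2s\beta=1/2 .
\]

Let $h(w)=c\exp(-2s^2|w|^2)$, normalized by $\int h^2dA=1$, where $dA$ is the area measure. Put $y_w=h(N-w)y\ne0$. For all $\lambda,\lambda'\in\C$,
\[
\int h(\lambda-w)h(\lambda'-w)\,dA(w)=e^{-s^2|\lambda-\lambda'|^2}
=\mathbb E\,e^{2i\Im(\bar\xi(\lambda-\lambda'))} .
\]
Expanding $y$ in eigenvectors of $N$, we obtain
\begin{gather*}
\int\|Wy_w\|^2dA=\mathbb E\|WU_\xi y\|^2\ge\frac14,\\
\int\|y_w\|^2dA=1,\qquad \int\|(N-w)y_w\|^2dA=\frac1{4s^2}=4\beta^2 .
\end{gather*}
Hence for some $w=w_0$
\[
8\|Wy_w\|^2\ge\|y_w\|^2+(2\beta)^{-2}\|(N-w)y_w\|^2 .
\]
The vector $x=y_{w_0}/\|y_{w_0}\|$ has $\|Wx\|^2\ge1/8$ and $\|(N-w_0)x\|^2\le28\beta^2$.
\end{proof}

The following lemma is our main tool. Neither the dimension nor $\|N\|$ enters its bounds.

\begin{lemma}\label{Lvar}
There is a constant $C_0\ge1$ with the following property. Let $A=N+B$ with $N$ normal and $\|B\|\le1$, and let $0<\delta\le1$. Let $\Lambda_1,\dots,\Lambda_m$ be distinct lines in $\C$, and let $\mu$ be $1/m$ times the arc length on their union. Then there is $E$ with $\|E\|\le\delta$ such that $M=A+E$ has no eigenvalues on these lines and
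\begin{equation}\label{weak}
\int_\Omega|\langle(w-M)^{-1}v,u\rangle|\,d\mu(w)\le\frac{C_0}{\delta}\,\mu(\Omega)^{1/2}
\end{equation}
for all unit vectors $u,v$ and all bounded Borel sets $\Omega$.
\end{lemma}

\begin{proof}
Put $f(\lambda)=\frac1m\sum_k\dist(\lambda,\Lambda_k)$. For a matrix $M$ let $F(M)$ be the sum of $f(\lambda)$ over its eigenvalues, counted with algebraic multiplicity. The function $F$ is continuous and grows at most linearly. So for $K\ge1$ there is an $E$ which maximizes
\begin{equation}\label{functional}
F(A+E)-\frac K2\|E\|_{HS}^2 .
\end{equation}
Fix such an $E$ and set $M=A+E$.

We first estimate the resolvent of $M$. For unit vectors $u,v$ put
\[
X=\langle\,\cdot\,,u\rangle v,\qquad g(w)=\langle(w-M)^{-1}v,u\rangle,
\]
so that $\det(w-M-tX)=(1-tg(w))\det(w-M)$. Since $\int_{\mathbb R}\log(1+y^2/x^2)\,dx=2\pi|y|$, we have
\begin{equation}\label{pot}
\frac1\pi\int_{|w|\le R}\log|w-\lambda|\,d\mu(w)=f(\lambda)+c(R)+o(1),\qquad R\to\infty,
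\end{equation}
locally uniformly in $\lambda$, with $c(R)$ independent of $\lambda$. Therefore
\[
F(M+tX)-F(M)=\lim_{R\to\infty}\frac1\pi\int_{|w|\le R}\log|1-tg(w)|\,d\mu(w),
\]
uniformly for $|t|=r$. By maximality the left side is at most $\frac K2(\|E+tX\|_{HS}^2-\|E\|_{HS}^2)$. Average over $|t|=r$. The term linear in $t$ disappears, and Jensen's formula gives
\[
\frac1\pi\int\log^+(r|g|)\,d\mu\le\frac{Kr^2}2\qquad\forall r>0 .
\]
With $r=e/s$ we get $\mu\{|g|>s\}\le16K/s^2$. Consequently
\begin{equation}\label{weakK}
\int_\Omega|g|\,d\mu\le\int_0^\infty\min\{\mu(\Omega),16K/s^2\}\,ds=8\sqrt{K\mu(\Omega)} .
\end{equation}
If $u=v$ is an eigenvector of $M$ with eigenvalue $\lambda$, then $g(w)=1/(w-\lambda)$. So (\ref{weakK}) excludes eigenvalues on the lines.

Next we estimate the operator norm of $E$. Off the lines $f=\Re\varphi$, where $\varphi$ is holomorphic and locally affine. Thus $F=\Re\tr\varphi(\cdot)$ near $M$, and the differential of $F$ at $M$ is $X\mapsto\Re\tr(WX)$ with $W=\varphi'(M)$. Since $E$ is a critical point of (\ref{functional}),
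\begin{equation}\label{crit}
KE=W^* .
\end{equation}
The convergence in (\ref{pot}) is that of harmonic functions off the lines, so we may differentiate it. This gives
\begin{equation}\label{Wint}
W=-\lim_{R\to\infty}\frac1\pi\int_{|w|\le R}(w-M)^{-1}d\mu(w).
\end{equation}
We may assume $W\neq0$. Put $a=1+\|E\|$. Since $W$ commutes with $M$ and $\|M-N\|\le a$, Lemma \ref{Lloc} applies with $\beta=2a$. It gives $w_0$ and a unit vector $x$ with
\[
\|Wx\|\ge\|W\|/3,\qquad\|(M-w_0)x\|\le13a .
\]
Let $u=Wx/\|Wx\|$ and compute $\langle Wx,u\rangle$ from (\ref{Wint}). For $|w-w_0|\le a$ use (\ref{weakK}) directly. For $|w-w_0|>a$ write
\[
(w-M)^{-1}x=\frac{x}{w-w_0}+\frac{(w-M)^{-1}(M-w_0)x}{w-w_0}.
\]
On each line, pair the points symmetric about the foot of the perpendicular from $w_0$. This shows that the principal value of $\int_{|w-w_0|>a}(w-w_0)^{-1}d\mu$ has modulus at most $\pi$. To the second term apply (\ref{weakK}) on the rings $2^na<|w-w_0|\le2^{n+1}a$. A disc of radius $r$ has measure at most $2r$, so
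\[
\pi\|Wx\|\le8\sqrt{2Ka}+\pi+\sum_{n\ge0}\frac{13a}{2^na}\,8\sqrt{2^{n+2}Ka}\le C\sqrt{Ka}.
\]
By (\ref{crit}) this means $\|E\|^2\le C(1+\|E\|)/K$. Since $K\ge1$, it follows that $\|E\|\le C_1K^{-1/2}$ with an absolute constant $C_1\ge1$. Take $K=(C_1/\delta)^2$ and $C_0=8C_1$.
\end{proof}

\begin{lemma}\label{Lline}
If $m=1$, the matrix $M$ of Lemma \ref{Lvar} satisfies
\[
\|(w-M)^{-1}\|\le(2C_0/\delta)^2\qquad\forall w\in\Lambda_1 .
\]
\end{lemma}

\begin{proof}
Let $w_0\in\Lambda_1$ and $\tau=\|(w_0-M)^{-1}\|$. Choose unit vectors $x,y$ with $(w_0-M)^{-1}y=\tau x$. By the resolvent identity,
\[
\tau x=(w-M)^{-1}y+\tau(w-w_0)(w-M)^{-1}x .
\]
Take the inner product with $x$ and integrate over a segment of $\Lambda_1$ of length $r=(\delta/(2C_0))^2$ which starts at $w_0$. By (\ref{weak}) we get $\tau r\le(1+\tau r)/2$, that is, $\tau\le1/r$.
\end{proof}

The last two lemmas are needed only for Theorem \ref{T2}. The first uses Friedrichs' method of similar operators \cite{friedrichs}. As in \cite{am2,shk10}, the smallness that matters is that of the columns of the perturbation.

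\begin{lemma}\label{Lround}
Let $\{e_j\}$ be mutually orthogonal projections with sum $I$. Let $N=\sum_jw_je_j$ with distinct $w_j\in\C$, and put
\[
\gamma^2=\max_j\sum_{k\ne j}|w_j-w_k|^{-2}.
\]
Let $Q$ commute with every $e_j$, and let $\|Q\|\le q$. Suppose $e$ is an orthogonal projection with
\[
\|(I-e)e_j\|\le\eta\quad\forall j,\qquad \eta\le1/6,\qquad30\eta q\gamma\le1 .
\]
Then there are $Y,Z$ with $\|Y\|\le1/2$, $\|Z\|\le2q$ and
\begin{equation}\label{simil}
(I+Y)(N+Q-eZe)=N(I+Y).
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
|X|=\max_k\|Xe_k\|,\qquad \mathcal DX=\sum_je_jXe_j,\qquad \mathcal GX=\sum_{j\ne k}\frac{e_jXe_k}{w_j-w_k}.
\]
Then $\|\mathcal DX\|\le|X|$, $|X'X|\le\|X'\|\,|X|$, and $N(\mathcal GX)-(\mathcal GX)N=X-\mathcal DX$. Also $\|\mathcal GX\|\le\gamma|X|$, because
\[
|\langle(\mathcal GX)x,y\rangle|\le|X|\sum_k\|e_kx\|\Big(\sum_{j\ne k}\frac{\|e_jy\|^2}{|w_j-w_k|^2}\Big)^{1/2}\le\gamma|X|\,\|x\|\,\|y\| .
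\]
If $Z=\mathcal DZ$, the identity $Z-eZe=(I-e)Z+eZ(I-e)$ shows that $|Z-eZe|\le2\eta\|Z\|$.

Consider the compact convex set of pairs $(Y,Z)$ with
\[
\mathcal DY=0,\quad\|Y\|\le1/2,\quad\mathcal DZ=Z,\quad\|Z-Q\|\le6\eta q .
\]
On this set $\|Z\|\le2q$, $|Z-eZe|\le4\eta q$ and $|Q-eZe|\le10\eta q$. Hence the continuous map
\[
Y'=\mathcal G[(I+Y)(Q-eZe)],\qquad Z'=Q+\mathcal D[(I+Y)(Z-eZe)]
\]
sends the set into itself. By Brouwer's theorem it has a fixed point $(Y,Z)$. For $X=(I+Y)(Q-eZe)$ we then have
\[
\mathcal DX=(Q-Z)+\mathcal D[(I+Y)(Z-eZe)]=0 .
\]
So $NY-YN=X$, which is (\ref{simil}).
\end{proof}

\begin{lemma}\label{Lmat}
For each $\delta\in(0,1]$ there is $\kappa_0(\delta)$ such that every matrix $A$ with $\|A\|\le1$ is within distance $\delta$ of a matrix $VNV^{-1}$, where $N$ is normal and $\|V\|\,\|V^{-1}\|\le\kappa_0(\delta)$.
\end{lemma}

\begin{proof}
Divide the square $|w|_\infty\le2$ into $n^2$ squares of side $\ell=4/n$, with centers $w_j$. Their boundaries lie on $m=2(n+1)$ lines, and $m\ell\le16$. Apply Lemma \ref{Lvar} to these lines, with normal part zero and with $\delta/2$ in place of $\delta$. We obtain $M$ with $\|M-A\|\le\delta/2$. The Riesz projections $p_j$ of $M$ for the small squares sum to $I$. The boundary of a small square has $\mu$-measure $4\ell/m$, so (\ref{weak}) and the Cauchy formula give
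\begin{equation}\label{powers}
\|(M-w_j)^kp_j\|\le\frac{\ell^km}{2\pi}\,\frac{2C_0}{\delta}\Big(\frac{4\ell}m\Big)^{1/2}\le\lambda\ell^k\quad\forall k\ge0,\qquad\lambda=\frac{3C_0}\delta .
\end{equation}
The number $\lambda$ does not depend on $n$.

Following Rota \cite{rota}, give the range of $p_j$ the Hilbert norm
\[
\|x\|_j^2=\sum_{k\ge0}(2\ell)^{-2k}\|(M-w_j)^kx\|^2 .
\]
Let $\mathcal H$ be the orthogonal sum of these spaces, with coordinate projections $e_j$, and define $J(x_j)_j=\sum_jx_j$. By (\ref{powers}),
\[
\|Je_j\|\le1,\qquad\|e_jJ^{-1}\|\le2\lambda,\qquad\|J\|\,\|J^{-1}\|\le2\lambda n^2 .
\]
Moreover $J^{-1}MJ=N+Q$, where $N=\sum w_je_j$, the operator $Q$ commutes with the $e_j$, and $\|Q\|\le q:=2\ell$.

For these $w_j$ we have $\gamma^2\le C\ell^{-2}\log(n+1)$. So $\eta=c(\log(n+1))^{-1/2}$ meets the numerical conditions of Lemma \ref{Lround}. Let $S=(J^*J)^{1/2}$, and let $e$ be its spectral projection for the interval $[\eta/(4\lambda),2/\eta]$. Since
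\[
\|Se_j\|=\|Je_j\|\le1,\qquad\|S^{-1}e_j\|=\|e_jJ^{-1}\|\le2\lambda,
\]
we have $\|(I-e)e_j\|\le\eta/2+\eta/2$. Take $Y,Z$ from Lemma \ref{Lround}. Then
\[
\|JeZeJ^{-1}\|\le\frac2\eta\cdot4\ell\cdot\frac{4\lambda}\eta\le\frac{C\log(n+1)}{n\delta}.
\]
Choose $n$, depending only on $\delta$, so that this is at most $\delta/2$. By (\ref{simil}),
\[
M-JeZeJ^{-1}=VNV^{-1},\qquad V=J(I+Y)^{-1},\qquad\|V\|\,\|V^{-1}\|\le6\lambda n^2 .
\]
It remains to identify $\mathcal H$ unitarily with the original space.
\end{proof}

\section{Proof of Proposition \ref{P1}}

From now on $\chi(\Omega)$ denotes the spectral projection of $T$ for a set $\Omega\subset\C$. If (\ref{sep}) holds at a point $z$ and $\|E\|_p\le1/(2\sigma)$, then $\|ER(z)\|\le1/2$. Therefore
\begin{equation}\label{stab}
(z-L-E)^{-1}=R(z)(I-ER(z))^{-1},\qquad\|\rho(T)(z-L-E)^{-1}\|\le2\sigma .
\end{equation}

\begin{proof}
The set $\Gamma_D$ is the union of the pieces
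\[
\mathcal A_\nu\cap\{\Re z=kDr_\nu\},\qquad\mathcal A_\nu\cap\{\Im z=kDr_\nu\},\qquad k\in\mathbb Z,\quad\nu\ge\nu(D).
\]
Sort the nonempty pieces into four families, by direction and by the parity of $\nu$. Let $\Gamma_D^i$ be the union of the $i$-th family. Note that $\Gamma_{2D}^i\subset\Gamma_D^i$. We first treat one family.

\smallskip
\emph{Claim.} Let $b\ge1$, $0<\eps\le1$ and $1\le i\le4$. There are $D,\sigma$ depending only on $p,b,\eps$ such that, whenever $\|B\|_p\le b$, some operator $T+B+E$ with $\|E\|_p\le\eps$ satisfies (\ref{sep}) on $\Gamma_D^i$.
\smallskip

For a piece $\gamma\subset\mathcal A_\nu$ of the family put
\[
\Omega_\gamma=\{t:\dist(t,\gamma)<Dr_\nu/2\},\qquad\chi_\gamma=\chi(\Omega_\gamma).
\]
By (\ref{nuD}), $\frac34 2^\nu<|t|_\infty<\frac94 2^\nu$ on $\Omega_\gamma$. Hence the sets $\Omega_\gamma$ of one family are pairwise disjoint, and
\[
C_p^{-1}r_\nu\le\rho(t)\le C_pr_\nu\qquad\forall t\in\Omega_\gamma,
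\]
where $C_p\ge1$ depends only on $p$. On the finite dimensional space $\chi_\gamma H$ the operator $T$ is normal and $\|\chi_\gamma B\chi_\gamma\|\le C_pbr_\nu$. Divide by $C_pbr_\nu$ and apply Lemma \ref{Lline} to the line containing $\gamma$. We obtain $E_\gamma$ acting in $\chi_\gamma H$ such that $M_\gamma=\chi_\gamma(T+B)\chi_\gamma+E_\gamma$ satisfies
\[
\|E_\gamma\|\le\frac{\eps r_\nu}{C_p},\qquad\|(z-M_\gamma)^{-1}\|\le\frac{s}{C_pr_\nu}\quad\forall z\in\gamma .
\]
Here $s$ depends only on $p,b,\eps$, and not on $D$. The orthogonal sum $E=\sum_\gamma E_\gamma\chi_\gamma$ has $\|E\|_p\le\eps$.

Put $B'=B+E$ and $b'=b+1$. Let $z\in\gamma$, $u\in\dom T$ and $f=(z-T-B')u$. With $u_1=\chi_\gamma u$ and $u_2=u-u_1$ we have
\[
(z-M_\gamma)u_1=\chi_\gamma(f+B'u_2),\qquad(z-T)u_2=(I-\chi_\gamma)(f+B'u).
\]
If $t\notin\Omega_\gamma$, then $|t-z|/\rho(z)\ge D/(2C_p)$. So (\ref{temp}) gives $\rho(t)/|t-z|\le\eta:=CD^{\theta-1}$, with $C$ depending only on $p$. Thus
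\[
\|\rho(T)u_1\|\le s(\|f\|+b'\|\rho(T)u_2\|),\qquad\|\rho(T)u_2\|\le\eta(\|f\|+b'\|\rho(T)u\|),
\]
and hence
\[
\|\rho(T)u\|\le s\|f\|+(1+sb')\eta\,(\|f\|+b'\|\rho(T)u\|).
\]
Choose $D$ so large that $(1+sb')\eta b'\le1/2$. Then $\|\rho(T)u\|\le(2s+1)\|f\|$. In particular $z-T-B'$ is injective, and it is invertible because its index is zero. The claim follows with $\sigma=2s+1$.

To finish, assume $\delta\le1$ and apply the claim four times, with $b+1$ in place of $b$. At step $i$ it is applied to $B+E_1+\dots+E_{i-1}$, the $i$-th family and $\eps=\eps_i$, and it produces $E_i,D_i,\sigma_i$. We take
\[
\eps_1=\delta/4,\qquad\eps_{i+1}=\min\{\eps_i,1/(6\sigma_i)\}.
\]
The corrections made after step $i$ have total norm at most $1/(2\sigma_i)$. By (\ref{stab}), the operator $T+B+E_1+\dots+E_4$ is $(D,\sigma)$-separated with $D=\max D_i$ and $\sigma=2\max\sigma_i$.
\end{proof}

\section{Proof of Proposition \ref{P2}}

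\begin{proof}
The constants in this proof depend only on $p,b,D,\sigma$. On $\Pi_j$ we have $C^{-1}\ell_j\le\rho\le C\ell_j$. By (\ref{temp}), $\rho(z)\le C(\rho(t)+|z-t|)$ for all $z,t$. Since $(z-T)R(z)=I+BR(z)$, it follows that
\begin{equation}\label{Rbound}
\|R(z)\|\le C/\ell_j\qquad\forall z\in\partial\Pi_j .
\end{equation}
Integration over $\partial\Pi_j$ now gives
\begin{equation}\label{blocks}
\|P_j\|\le C,\qquad\|\rho(T)P_j\|\le C\ell_j,\qquad\|(L-z_j)P_j\|\le C\ell_j .
\end{equation}
Let $H^0$ be the linear span of the $\phi_k$, and put
\[
A_j^1=P_j,\quad A_j^2=\ell_jP_j\rho(T)^{-1},\quad A_j^3=\big(\ell_j^{-1}\rho(T)P_j\big)^*,\quad A_j^4=P_j^* .
\]
We will show that
\begin{equation}\label{square}
\sum_j\|A_j^if\|^2\le C\|f\|^2\qquad\forall f\in H^0,\quad1\le i\le4 .
\end{equation}
Fix a finite set $J$ of indices. Let $\Theta$ be the least constant such that
\[
\sum_{j\in J}\|A_j^if\|^2\le\Theta^2\|f\|^2\qquad\forall f\in H,\quad i=1,3 .
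\]
It is finite by (\ref{blocks}). We will bound it independently of $J$.

For a square $Q$, let $aQ$ be the concentric square with side $a$ times as long. For $j\ge1$ let $Q_j^n$ be the dyadic square of side $2^n\ell_j$ containing $\Pi_j$, and let $Q_0^n=2^n\Pi_0$. Put
\[
\Delta_j^n=3Q_j^{n+1}\setminus3Q_j^n .
\]
For each $j$ and $m$, the plane is the disjoint union of $3Q_j^m$ and the rings $\Delta_j^n$, $n\ge m$. If $t\in3Q_j^{n+1}$, then by (\ref{temp})
\begin{equation}\label{sizes}
C^{-1}2^{-Cn}\le\rho(t)/\ell_j\le C2^{n\theta}.
\end{equation}
For given $t$ and $n$ this leaves at most $C(n+1)$ values of $\ell_j$, since $\ell_j$ is a power of $2$. Two consequences follow. First, there are at most $C(n+1)$ distinct squares $Q_j^n$ for which $t\in\Delta_j^n$. Second, the number of $j$ with $t\in3Q_j^m$ is bounded in terms of $m$. By (\ref{blocks}) and (\ref{sizes}), so is $\|A_j^i\chi(3Q_j^m)\|$. Hence
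\begin{equation}\label{near}
\sum_j\|A_j^i\chi(3Q_j^m)f\|^2\le C_m^2\|f\|^2 .
\end{equation}

We turn to the rings. Fix $n$ and $j$, and write
\[
Q=Q_j^n,\qquad\chi=\chi(\Delta_j^n),\qquad G(\zeta)=\sum_{t_k\in\Delta_j^n}\frac{\langle\,\cdot\,,\phi_k\rangle\phi_k}{\zeta-t_k}.
\]
The function $G$ is holomorphic near $2Q$. The distance from $2Q$ to $\Delta_j^n$ is at least $2^{n-1}\ell_j$, so (\ref{sizes}) gives
\begin{equation}\label{Gbound}
\|\rho(T)G(\zeta)\|+\ell_j\|G(\zeta)\|\le C2^{-n(1-\theta)}\qquad\forall\zeta\in2Q .
\end{equation}
For $\zeta\in\partial(2Q)$ put
\[
K_j(\zeta)=\frac1{2\pi i}\int_{\partial\Pi_j}\frac{R(z)}{\zeta-z}\,dz .
\]
Then $K_j=K_jP_j=P_jK_j$, and $\|K_j(\zeta)\|\le C/(2^n\ell_j)$ by (\ref{Rbound}). For $z\in\partial\Pi_j$ we have
\[
R(z)\chi=G(z)+R(z)BG(z),\qquad\chi R(z)=G(z)+G(z)BR(z).
\]
Integrate these identities over $\partial\Pi_j$, and represent $G(z)$ by its Cauchy integral over $\partial(2Q)$. The result is
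\begin{align*}
P_j\chi&=\frac1{2\pi i}\int_{\partial(2Q)}K_j(\zeta)\,P_jB_0\,\rho(T)G(\zeta)\,d\zeta,\\
\chi P_j&=\frac1{2\pi i}\int_{\partial(2Q)}G(\zeta)B_0\,\rho(T)P_j\,K_j(\zeta)\,d\zeta .
\end{align*}
Define
\[
Y^1=B_0\rho(T)G,\quad Y^2=\ell_jB_0G,\quad Y^3=B_0^*(\rho(T)G)^*,\quad Y^4=\ell_jB_0^*G^* .
\]
Put $i'=1$ for $i=1,2$, and $i'=3$ for $i=3,4$. The two integral formulas and Cauchy's inequality give
\[
\|A_j^i\chi f\|^2\le\frac{C}{|\partial(2Q)|}\int_{\partial(2Q)}\|A_j^{i'}Y^i(\zeta)\chi f\|^2\,|d\zeta| .
\]
For fixed $n$, the objects $\ell_j$, $\chi$ and $Y^i$ depend on $j$ only through $Q$. Sum first over the $j\in J$ which share the same $Q$, using (\ref{Gbound}) and the definition of $\Theta$. Then sum over the distinct squares $Q$. We obtain
\begin{equation}\label{far}
\sum_{j\in J}\|A_j^i\chi(\Delta_j^n)f\|^2\le C(n+1)\,4^{-n(1-\theta)}\,\Theta^2\|f\|^2 .
\end{equation}
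By (\ref{near}), (\ref{far}) and Minkowski's inequality, for $f\in H^0$ and all four $i$,
\[
\Big(\sum_{j\in J}\|A_j^if\|^2\Big)^{1/2}\le\Big(C_m+C\Theta\sum_{n\ge m}\sqrt{n+1}\;2^{-n(1-\theta)}\Big)\|f\| .
\]
Choose $m$ so that the coefficient of $\Theta$ is at most $1/2$. The cases $i=1,3$ give $\Theta\le2C_m$. Since $J$ was arbitrary, (\ref{square}) follows.

The space $H^0$ is dense in $H$ and is a core for $\rho(T)$. So (\ref{square}) gives (\ref{weighted}), the upper bound in (\ref{riesz}), and
\begin{equation}\label{bilinear}
\sum_j|\langle P_jf,g\rangle|=\sum_j|\langle P_jf,P_j^*g\rangle|\le C\Big(\sum_j\|P_jf\|^2\Big)^{1/2}\|g\|\quad\forall f,g\in H .
\end{equation}

It remains to prove completeness. As in \cite{motsh,ms26}, we integrate over large contours. For large $z\in\Gamma_D$,
\[
\langle R(z)\phi_k,\phi_n\rangle=\frac{\langle\phi_k,\phi_n\rangle}{z-t_k}+\frac{\langle(I+BR(z))B\phi_k,\phi_n\rangle}{(z-t_k)(z-t_n)},
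\]
and the last term is $O(|z|^{-2})$ because $\|BR(z)\|\le b\sigma$. Integrate over $|z|_\infty=2^\nu$ and let $\nu\to\infty$. This gives $\sum_j\langle P_jf,g\rangle=\langle f,g\rangle$ for $f,g\in H^0$, and then for all $f,g$ by (\ref{bilinear}). Taking $g=f$ in (\ref{bilinear}) yields the lower bound in (\ref{riesz}).
\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}

Suppose $L$ is separated. The map $f\mapsto(P_jf)_j$ from $H$ to the orthogonal sum $\bigoplus H_j$ is bounded above and below by (\ref{riesz}). Its range contains all finite sequences, so it is an isomorphism. Write $L_j=L|_{H_j}$.

We can now perturb the blocks $L_j$ independently. Let $F_j$ act in $H_j$ with $\|F_j\|\le\eps\ell_j$. By (\ref{riesz}) and (\ref{weighted}), the operator $F=\sum_jF_jP_j$ satisfies
\begin{equation}\label{lift}
F\in\Bp,\qquad\|F\|_p\le C\eps,\qquad(L+F)|_{H_j}=L_j+F_j,
\end{equation}
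where $C$ depends only on $p,b,D,\sigma$.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mathcal O$ be the set of $B$ for which $T+B$ is $(D,\sigma)$-separated for some $D$ and $\sigma$. It is dense by Proposition \ref{P1} and open by (\ref{stab}). Proposition \ref{P2} gives the basis property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{P1} there is $E_0$ with $\|E_0\|_p\le\delta/2$ such that $L=T+B+E_0$ is $(D,\sigma)$-separated. The numbers $D,\sigma$, and hence all constants below, depend only on $p,b,\delta$. Choose $\eps>0$ so that $C\eps\le\delta/2$ in (\ref{lift}).

By (\ref{blocks}), $\|L_j-z_j\|\le C\ell_j$. Apply Lemma \ref{Lmat} to each $(L_j-z_j)/(C\ell_j)$. We obtain $F_j$, $V_j$ and normal $N_j$ in $H_j$ with
\[
L_j+F_j=V_jN_jV_j^{-1},\qquad\|F_j\|\le\eps\ell_j,\qquad\|V_j\|\le1,\qquad\|V_j^{-1}\|\le C .
\]
Put $E=E_0+F$. Identify $\bigoplus H_j$ unitarily with $H$, and define $V(x_j)_j=\sum_jV_jx_j$. Then $\|E\|_p\le\delta$, and $\|V\|\,\|V^{-1}\|$ is bounded in terms of $p,b,\delta$.

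The closed operator $V^{-1}(L+F)V$ extends the normal operator $N=\bigoplus N_j$. The spectrum of $N$ is discrete, because $\|N_j-z_j\|\le C\ell_j=o(|z_j|)$. For $z\notin\Sp N$ the operator $z-V^{-1}(L+F)V$ is surjective and has index zero, so it is injective. Hence it coincides with $z-N$.
\end{proof}

\section{Proof of Proposition \ref{P3} and Theorem \ref{T3}}

\begin{proof}[Proof of Proposition \ref{P3}]
By (\ref{blocks}), $\|(T-z_j)x\|\le C\ell_j\|x\|$ for $x\in H_j$. So no nonzero $x\in H_j$ is orthogonal to all $\phi_k$ with $|t_k-z_j|\le C\ell_j$, and
\[
\dim H_j\le\#\{k:|t_k-z_j|\le C\ell_j\}.
\]
By (\ref{temp}), the disc on the right is covered by a bounded number of discs $\{t:|t-z|\le\rho(z)\}$. Thus (\ref{gap}) implies $\sup\dim H_j<\infty$.

For the converse let $f\in\chi(\Pi_i)H$, so that $\|(L-z_i)f\|\le C\ell_i\|f\|$. For a large constant $a$ put
\[
J_i=\{j:|z_j-z_i|\le a(\ell_i+\ell_j)\}.
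\]
If $j\notin J_i$, then $\|(L-z_i)x\|\ge a\ell_i\|x\|$ on $H_j$ by (\ref{blocks}). So if $P_jf=0$ for all $j\in J_i$, then (\ref{riesz}) gives $\|(L-z_i)f\|\ge ca\ell_i\|f\|$. For large $a$ this forces $f=0$. Therefore
\[
\#\{k:t_k\in\Pi_i\}\le\sum_{j\in J_i}\dim H_j .
\]
Apply (\ref{temp}) with $z$ the center of the larger of $\Pi_i,\Pi_j$. It shows that $\ell_j$ is comparable to $\ell_i$ for $j\in J_i$, so $\#J_i$ is bounded. In the same way, each disc $\{t:|t-z|\le\rho(z)\}$ meets a bounded number of squares. Hence $\sup\dim H_j<\infty$ implies (\ref{gap}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $L=T+B$ be $(D,\sigma)$-separated, and let $\mathcal U$ be the open ball of radius $1/(2\sigma)$ about $B$ in $\Bp$. By (\ref{stab}), $T+B'$ is $(D,2\sigma)$-separated for $B'\in\mathcal U$. Its Riesz projections depend continuously on $B'$, so their ranks are $\dim H_j$.

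Suppose $F$ is as in (\ref{lift}) and $B+F\in\mathcal U$. The eigenvalues of $L_j+sF_j$, $0\le s\le1$, cannot meet $\Gamma_D$. Hence the eigenvalues of $L+F$ in $\Pi_j$ are exactly those of $L_j+F_j$, with the same multiplicities.

(1) By Proposition \ref{P3}, $\dim H_j\le q$ for some $q$ and all $j$. Put $L_j$ in triangular form in an orthonormal basis of $H_j$. To each diagonal entry in turn add one of the numbers $k\eps\ell_j/q$, $0\le k<q$, so that its distance from all earlier entries is at least $\eps\ell_j/(2q)$. This is possible because each earlier entry excludes at most one $k$. By (\ref{lift}) we obtain a point $B_1\in\mathcal U$, as close to $B$ as we like.

For $B'\in\mathcal U$ let $d_j(B')$ be the discriminant of the numbers $(\lambda-z_j)/\ell_j$, where $\lambda$ runs over the eigenvalues of $T+B'$ in $\Pi_j$. Then $\inf_j|d_j(B_1)|>0$. The discriminant is a polynomial, determined by $\dim H_j$, in the power sums
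\[
\tr\frac1{2\pi i}\int_{\partial\Pi_j}\Big(\frac{z-z_j}{\ell_j}\Big)^n(z-T-B')^{-1}dz,\qquad1\le n\le q .
\]
The operators under the trace have rank at most $q$. By (\ref{stab}), (\ref{Rbound}) and the resolvent identity, they are bounded and Lipschitz in $B'\in\mathcal U$, uniformly in $j$. So $\inf_j|d_j(B')|>0$ for all $B'$ near $B_1$.

For such $B'$ the eigenvalues in $\Pi_j$ are simple and at least $c\ell_j$ apart. By the Lagrange interpolation formula and (\ref{blocks}), their rank one projections are uniformly bounded. Each block has at most $q$ of them, so (\ref{riesz}) shows that the normalized eigenvectors form a Riesz basis. We have found an open set of such $B'$ arbitrarily close to each point of the dense set $\mathcal O$. This proves (1).

(2) Let $\mathcal U_n$ be the set of $B'\in\Bp$ for which $T+B'$ has an isolated, algebraically simple eigenvalue whose Riesz projection has norm greater than $n$. It is open, by (\ref{stab}) applied on a small circle about that eigenvalue. We show that it is dense.

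Let $B\in\mathcal O$ and let $\eps>0$ be small. By Proposition \ref{P3} the numbers $\dim H_j$ are unbounded. So some $L_j$ has two eigenvalues, counted with multiplicity, at distance less than $\eps\ell_j$. Put them first in an orthonormal upper triangular form of $L_j$. A perturbation $F_j$ of norm at most $4\eps\ell_j$ keeps the triangular form and turns the leading $2\times2$ block into
\[
\begin{bmatrix}\lambda&a\\0&\lambda+\tau\end{bmatrix},\qquad|a|\ge\eps\ell_j,\qquad0<|\tau|<\eps\ell_j/n,
\]
with $\lambda$ different from all other diagonal entries. Leave the other blocks unchanged. Then $\lambda$ is a simple eigenvalue of $L+F$, and its projection has norm at least $|a/\tau|>n$. By (\ref{lift}), $\|F\|_p\le C\eps$. So $\mathcal U_n$ is dense, and $\bigcap_n\mathcal U_n$ is a dense $G_\delta$ set by Baire's theorem.

Suppose that some root vectors of $T+B'$ form a Schauder basis. The Riesz projection of a simple eigenvalue annihilates the root vectors of all other eigenvalues, so it is one of the coordinate projections of this basis. These are uniformly bounded. Hence $B'\notin\bigcap_n\mathcal U_n$.
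\end{proof}

\section{Further remarks}

\subsection{}
The correction in Theorem \ref{T2} has small norm, but in general it must have the same order as $B$. To see this we modify the example in \cite[Section 7.1]{am2}. Let $p=0$ and $t_k=k$. On the span of $\phi_{2m-1},\phi_{2m}$ let
\[
B=\frac12\begin{bmatrix}0&s_m\\-s_m&0\end{bmatrix},\qquad s_m^2+h_m^2=1 .
\]
The eigenvalues of $T+B$ are $\lambda_m^\pm=2m-\frac12\pm\frac12h_m$, and their projections have norm $1/h_m$. Let $h_m$ run through the values $1/n$, $n\ge1$, taking each of them infinitely often.

Fix $n$ and let $m\to\infty$ along the indices with $h_m=1/n$. On the circles $|z-\lambda_m^+|=1/(3n)$ the operators $R(z)$ are uniformly bounded, and $R(z)^*\to0$ strongly. So $\|ER(z)\|\to0$ on these circles for every compact $E$. It follows that $T+B+E$ has rank one Riesz projections whose norms tend to $n$. Since $n$ is arbitrary, no compact correction produces a basis of root vectors.

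\subsection{}\label{appl}
We give three applications to differential operators.

The first is the oscillator $T=-d^2/dx^2+|x|^\beta$, $\beta>1$, considered in \cite{am2,ms19}. Its eigenvalues are of order $k^\alpha$ and its gaps are of order $k^{\alpha-1}$, with $\alpha=2\beta/(\beta+2)$. Thus (\ref{gap}) holds exactly when $p\le1/2-1/\beta$. A potential bounded by $C(1+|x|)^\gamma$, $0\le\gamma<\beta$, belongs to $\Bp$ with $p=\gamma/\beta$. Theorems \ref{T1} and \ref{T2} cover this whole range, whereas (\ref{gap}) and (\ref{MM}) require $\gamma\le\beta/2-1$. For example, the spectral projections of $-d^2/dx^2+x^2+2ix$ grow like $\exp(c\sqrt k)$ \cite{msv}. Nevertheless this operator becomes similar to a normal one after a correction of arbitrarily small $\mathcal B_{1/2}$-norm.

Next let $T$ be a selfadjoint or normal elliptic operator of order $m>0$ on a closed manifold of dimension $d$. For $s<m$, the space $\mathcal B_{s/m}$ consists of all bounded operators from the Sobolev space $H^s$ to $L^2$. Condition (\ref{MM}) requires $d\le m-s$. Theorem \ref{T1} gives a Riesz basis with parentheses for an open dense set of perturbations in every dimension. If $d>m-s$, then (\ref{gap}) fails by Weyl's law, and Theorem \ref{T3} shows that typically the parentheses cannot be removed.

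Finally, let $T=-2i\,\partial/\partial\bar z$ act on $\C^2$-valued functions on a flat torus. It is normal and its eigenvalues form a lattice, so (\ref{gap}) holds with $p=0$. There are smooth matrix potentials $B$ with $\Sp(T+B)=\C$; they occur at the magic parameters of the chiral model of twisted bilayer graphene \cite{bewz}. By Theorem \ref{T3}, the eigenvectors of $T+B$ nevertheless form a Riesz basis for an open dense set of bounded operators $B$.

In all these examples our corrections are in general nonlocal. The theorems do not decide the basis property for an individual potential, and they do not assert that the correction can be chosen to be a potential.

\end{document}
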